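\documentclass[11pt,reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage[a4paper,left=2.5cm,right=2.5cm,top=3cm,bottom=3cm]{geometry}
\usepackage[parfill]{parskip}
\usepackage{amsmath,amssymb,amsthm,mathtools,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}

\newcommand{\T}{\mathbb T}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\CC}{\mathbb C}
\newcommand{\eps}{\varepsilon}
\newcommand{\ham}{\dot H^{-\frac12}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\step}[1]{\underline{\textsc{Step #1}}:}

\title[Failure of the vanishing viscosity limit for SQG]{Loss of Hamiltonian compactness and failure of the vanishing viscosity limit for the surface quasi-geostrophic equation}
\author{Claude}
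\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We construct smooth initial data, bounded from below and strongly convergent in $L^1_x\cap\ham_x$, for which the vanishing viscosity limit of the unforced surface quasi-geostrophic equation is not a weak solution of the inviscid equation. Compactness in the Hamiltonian norm is lost instantaneously, and the limit retains an arbitrarily small fraction of the Hamiltonian. In particular, the compactness theorem of Delort for one-signed vorticities does not extend to this equation. The solutions are chains of concentrated vortices whose weakest parts act as massless elastic struts. They are built as holomorphic functions of time.
\end{abstract}

\maketitle

\section{Introduction}

On $\T^2=\R^2/\Z^2$, and for scalars with zero average, we study the surface quasi-geostrophic equation
\begin{equation}\label{SQG}\tag{SQG}
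\partial_t\theta+u\cdot\nabla\theta=0,\qquad u=\nabla^\perp(-\Delta)^{-\frac12}\theta,\qquad \theta(0)=\theta_0,
\end{equation}
as the limit for $\nu\to0$ of
\begin{equation}\label{SQGnu}\tag{SQG$_\nu$}
\partial_t\theta^\nu+u^\nu\cdot\nabla\theta^\nu+\nu(-\Delta)^{\frac12}\theta^\nu=0,\qquad u^\nu=\nabla^\perp(-\Delta)^{-\frac12}\theta^\nu,\qquad \theta^\nu(0)=\theta^\nu_0 .
\end{equation}
Smooth data give global smooth solutions of \eqref{SQGnu} \cite{KNV}. The Hamiltonian $\|\theta\|^2_{\ham}$ is formally conserved by \eqref{SQG}, and the nonlinearity is strongly continuous on $\ham(\T^2)$. The basic question about the inviscid limit is therefore whether strong convergence in $\ham(\T^2)$ propagates in time and, if not, whether the weak limit solves \eqref{SQG} anyway.

De Rosa, Latocca and Park \cite{DLP} proved that it does propagate when $\{|\theta_0^\nu|^{4/3}\}_\nu$ is equi-integrable. They asked \cite[Section 4.2]{DLP} whether the dynamics can destroy the compactness of the Hamiltonian for good initial data. The question is raised again in \cite{DY}, for data which are strongly compact in the Hamiltonian norm.

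\subsection{Main results}
We show that compactness can be lost and that the limit can fail to be a solution.

\begin{theorem}\label{T:viscous}
Let $\eps\in(0,1)$. There are zero average data $\theta_0^\nu\in C^\infty(\T^2)$, with $\theta^\nu_0\ge-1$, such that
\[
\theta_0^\nu\to\theta_0\qquad\text{strongly in }L^1(\T^2)\cap\ham(\T^2)\text{ as }\nu\to0
\]
and the following holds. For every $t\ge0$, the smooth solutions $\theta^\nu(t)$ of \eqref{SQGnu} converge to a limit $\theta(t)$, strongly in $L^1(\T^2)$ and weakly in $\ham(\T^2)$. Moreover
\begin{itemize}
\item[(a)] $\|\theta(t)\|_{\ham}<\|\theta_0\|_{\ham}=\lim_{\nu\to0}\|\theta^\nu(t)\|_{\ham}$ for every $t>0$;
\item[(b)] $\|\theta(t)\|_{\ham}\le\eps\|\theta_0\|_{\ham}$ for every $t\ge\eps$;
\item[(c)] $\theta$ is not a weak solution of \eqref{SQG} in the sense of Definition \ref{D:weak}.
\end{itemize}
\end{theorem}

By (a), no subsequence converges strongly in $L^2(I;\ham(\T^2))$, for any time interval $I$. Constants do not affect the dynamics, so the lower bound on the data is the periodic form of a sign condition. The mechanism is inviscid, and Theorem \ref{T:viscous} follows from the next result.

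\begin{theorem}\label{T:inviscid}
Let $\eps\in(0,1)$. There are zero average classical solutions $\theta_n\in C^0([0,n];H^4(\T^2))$ of \eqref{SQG}, with $\theta_n\geq-1$, such that $\theta_n(0)\to\theta_0$ strongly in $L^1(\T^2)\cap\ham(\T^2)$ and all the conclusions of Theorem \ref{T:viscous} hold for $\theta_n$ as $n\to\infty$.
\end{theorem}

\subsection{Related literature and new contributions}
Global weak solutions of \eqref{SQG} have been obtained by compactness for data in $L^2$ \cite{Res}, in $L^p$ with $p>\frac43$ \cite{Mar}, in $L^{4/3}$ \cite{DLP,DY} and in the Lorentz space $L^{4/3,2}$ \cite{CIN}. In each case the approximations converge strongly in the Hamiltonian norm, at least locally. The example of non-compactness in \cite[Section 4.2]{DLP} is already non-compact at $t=0$. Convex integration gives weak solutions which do not conserve the Hamiltonian \cite{BSV,DGR,IL,BJN}, by now in $L^p$ for all $p<3$ \cite{L3}, but these are not known to be limits of smooth unforced solutions. To our knowledge, Theorem \ref{T:viscous} is the first example in which the unforced SQG dynamics creates a defect in the Hamiltonian. It is also the first in which an inviscid limit is not a solution.

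For the Euler equations these questions go back to DiPerna and Majda \cite{DM}. In two dimensions, Delort \cite{Del} proved that limits of solutions with bounded energy and one-signed vorticity bounded in $L^1$ are weak solutions, even if energy concentrates; see also \cite{Sch}. Strong compactness holds for Baire generic data \cite{Gal}. By (c), the analogue of Delort's statement is false for \eqref{SQG}, even when the scalars converge strongly in $L^1$.

We now describe the construction. Place small positive vortices along a closed curve $Z(x,t)$, with line density $m(x)\ll1$ and spacing $e^{-1/m(x)^2}$. The kernel $1/|x|$ is logarithmically divergent on curves. As a result, to leading order the Hamiltonian is a multiple of $\int|Z_x|^{-1}dx$, \emph{however small $m$ is}, and
\begin{equation}\label{model}
m\,\partial_tZ=\partial_x\big(Z_x^\perp/|Z_x|^3\big).
\end{equation}
Near a straight line, \eqref{model} consists of one forward and one backward heat equation. We may thus prescribe the energy density $|Z_x|^{-1}$ both at $t=0$ and at $t=T$. We let $m\to0$ on a compact set $K$ of almost full measure. At $t=0$ the energy density approximates a singular doubling measure which does not charge $K$. At positive times the energy spreads along the whole curve, so most of it is carried by vortices that disappear in the limit. These vortices still push on the others, which is why the limit does not solve the equation.

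There are two difficulties. The first is to control the chain uniformly over all scales, although its initial shape approximates a snowflake curve. The second is that the vortex cores must stay coherent for a number of turnovers which is exponentially large compared with the ratio between their distance and their size. The known localization results \cite{GR,Ros,CGM} are far from this regime. We solve the core equations in complex time, where their oscillations become damped.

Several of the tools are borrowed. Prescribing half of the data for an ill-posed interface is the idea of Duchon and Robert \cite{DR}; see also \cite{CO}. Singular measures with almost optimal doubling are due to Beurling and Ahlfors \cite{BA} and Kahane \cite{Kah}. Integration from the vertices of a complex domain is classical for singularly perturbed ordinary differential equations \cite{CRSS}. Our a priori estimate is proved by blow-up, in the manner of Simon \cite{Sim}.

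\section{Notations and preliminaries}

The constants $c,C>0$, and those implicit in $O(\cdot)$ and $\approx$, are absolute unless stated otherwise. We fix $\gamma:=10^{-3}$. The parameter $\delta>0$ is always smaller than a suitable absolute constant.

\subsection{The kernel and weak solutions}
Let $G(x):=\sum_{n\in\Z^2\setminus\{0\}}|n|^{-1}e^{2\pi in\cdot x}$, the trace on a plane of the doubly periodic Newtonian potential. It is even, bounded from below and analytic outside $\Z^2$, and $G(x)-|x|^{-1}$ is analytic near $0$. We write $\theta=2\pi(\rho-\int\rho)$ with $\rho\ge0$. Then
\[
u=\nabla^\perp G*\rho,\qquad \|\theta\|_{\ham}^2=2\pi\mathcal E(\rho),\qquad \mathcal E(\rho):=\iint G(x-y)\rho(x)\rho(y)\,dxdy .
\]
For bounded $\rho$ and smooth $\varphi$ we have
\begin{equation}\label{nonlin}
\mathcal N_\varphi(\theta):=\int\theta u\cdot\nabla\varphi=\pi\iint\nabla^\perp G(x-y)\cdot\big(\nabla\varphi(x)-\nabla\varphi(y)\big)\rho(x)\rho(y)\,dxdy .
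\end{equation}
The quadratic form $\mathcal N_\varphi$ extends continuously to $\ham(\T^2)$; see \cite{Mar} and \cite[Section 2.4]{DLP}.

\begin{definition}\label{D:weak}
A zero average $\theta\in L^2_{\rm loc}([0,\infty);\ham(\T^2))$ is a weak solution of \eqref{SQG} if
\[
\int_0^\infty\big(\langle\theta,\partial_t\varphi\rangle+\mathcal N_{\varphi(t)}(\theta(t))\big)\,dt=-\langle\theta_0,\varphi(0)\rangle\qquad\forall\varphi\in C_c^\infty([0,\infty)\times\T^2).
\]
\end{definition}

\subsection{The complexified plane}
We write points of $\CC^2$ as $Z=Z_1+JZ_2$ and multiply them by the rule $J^2=-1$. This makes $\CC^2$ a commutative Banach algebra with norm $|Z|:=\max|Z_1\pm iZ_2|$. On $\R^2$ the norm is Euclidean and $JZ=Z^\perp$. We identify $x\in\R$ with $(x,0)$. The inequality $|\log Z|\le a$ means that $Z=\exp Z'$ for some $|Z'|\le a$.

We call $Z$ \emph{almost real} if $Z=Y(1+e)$ with $Y\in\R^2\setminus\{0\}$ and $|e|<\frac1{10}$. On almost real points
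\[
P(Z):=Z\,(Z_1^2+Z_2^2)^{-\frac32}
\]
is holomorphic and multiplicative, and $P'(1)(\xi+J\eta)=-2\xi+J\eta$.

\subsection{Weights}
Let $K\subset\R/\Z$ be a compact set with $0<|K|<1$, free of ternary rationals, on which the frequency of the ternary digit $1$ converges uniformly to $\frac13$. By Egorov's theorem $|K|$ can be taken arbitrarily close to $1$. The next lemma provides the line density $m$ and the initial energy density $g_1$.

\begin{lemma}\label{L:weights}
For every $\delta$ and $n\ge2$ there are positive $1$-periodic Lipschitz functions $m=m_n$ and $g_\lambda=g_{\lambda,n}$, with $g_\lambda$ continuous in $\lambda\in[0,1]$ and $g_0=1$, such that the following holds for $d:=m^{25}$ and $\mu:=m\,dx$.
\begin{itemize}
\item[(W1)] $m\le\delta^4$, $|d'|\le1$ and $|(\log g_\lambda)'|\le\lambda\delta/d$.
\item[(W2)] $cR^{0.63}\le\mu(B_{Rr}(x))/\mu(B_r(x))\le CR^{1.27}$ for all $x\in\R$, $r>0$ and $R\ge1$.
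\item[(W3)] Given $\bar x$, $r\le1$ and $\lambda$, there is $\bar g>0$ such that, for all $\phi\in C_c^\infty(\R)$,
\[
\Big|\int\phi\Big(\frac{x-\bar x}r\Big)\Big(\frac{g_\lambda}{\bar g}-1\Big)dx\Big|\le C_\phi\lambda\delta r ,
\]
and $|\log(g_\lambda/\bar g)|\le C_R\lambda\delta\log(2/d)$ on $B_{Rr}(\bar x)$ for all $R\geq1$.
\item[(W4)] For $\kappa>0$ the set $\{m_n\le\kappa\}$ contains $K$ if $n$ is large. It is contained in a neighbourhood of $K$, independent of $n$, which shrinks to $K$ as $\kappa\to0$. Moreover
\[
\int_0^1g_{1,n}\,dx\approx1,\qquad\lim_{\kappa\to0}\sup_n\int_{\{m_n\le\kappa\}}g_{1,n}\,dx=0 .
\]
\end{itemize}
The constants in {\rm(W1)--(W3)} do not depend on $K$, $\delta$ or $n$.
\end{lemma}

\begin{proof}
For $\beta\in[0,\frac14]$ let $\sigma_\beta$ be the periodic measure, of mass one per period, which splits the mass of each ternary interval in the proportions $\frac{1-\beta}3,\frac{1+2\beta}3,\frac{1-\beta}3$. Set $\langle\sigma_\beta\rangle_Q:=\sigma_\beta(Q)/|Q|$. The two outer proportions agree, so adjacent ternary intervals of equal length have masses in ratio at most $\frac{1+2\beta}{1-\beta}$. Let $\psi$ be supported within distance $R|Q|$ of a ternary interval $Q$, with $|\psi|+|Q||\psi'|\le1$. Summing the martingale differences, of which the $l$-th contributes $O_R(3^{-l}\beta\sigma_\beta(Q))$, gives
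\begin{equation}\label{mart}
\Big|\int\psi\,d\sigma_\beta-\langle\sigma_\beta\rangle_Q\int\psi\,dx\Big|\le C_R\beta\sigma_\beta(Q).
\end{equation}

Let $\ell:=\frac1n+\dist(\cdot,K)$, let $\varsigma$ be a standard mollifier, and set
\[
\Gamma_\beta(x):=\int\frac1{\ell(x)}\varsigma\Big(\frac{x-y}{\ell(x)}\Big)d\sigma_\beta(y).
\]
The maximal ternary intervals $Q$ with $|Q|\le\inf_Q\ell$ form a partition, and $\ell\approx|Q|$ on each of them. Let $\Gamma^*_\beta$ equal $\langle\sigma_\beta\rangle_Q$ on each such $Q$. By doubling and \eqref{mart},
\[
|\log(\Gamma_\beta/\Gamma_\beta^*)|\le C\beta,\qquad|(\log\Gamma_\beta)'|\le C\beta/\ell .
\]
A ternary interval of generation $l$ which meets $K$ has $\sigma_{1/4}$-mass $2^{-5l/3+o(l)}$, and $\frac{5\log2}{3\log3}>1+\frac1{25}$. Every ternary interval of generation $l$ has $\sigma_{1/4}$-mass at least $4^{-l}$. Hence
\begin{equation}\label{mell}
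c\,\ell^{0.27}\le\Gamma_{1/4}\le C_K\ell^{1/25}.
\end{equation}

Take $g_\lambda:=\Gamma_{\lambda\delta}$ and $m:=\eps_1\Gamma_{1/4}$. If $\eps_1=\eps_1(K,\delta)$ is small, then $d\le\ell$ and (W1) holds. Let $Q\ni\bar x$ be a ternary interval with $|Q|\approx\max(r,\ell(\bar x))$. Then $\mu(B_r(\bar x))\approx\eps_1r\langle\sigma_{1/4}\rangle_Q$. Since each generation multiplies the mass by $\frac14$ or $\frac12$, (W2) follows. In (W3) take $\bar g:=\langle\sigma_{\lambda\delta}\rangle_Q$. If $r\ll\ell(\bar x)$ use the derivative bound, and otherwise apply the proof of \eqref{mart} to the stopped martingale $\Gamma^*_{\lambda\delta}$. Finally $\sigma_\delta(K)=0$ by the law of large numbers. Together with \eqref{mell} and $g_1\approx\Gamma_\delta^*$ this gives (W4).
\end{proof}

\subsection{The reference chain}
Let $s:=c_*e^{-1/m^2}$, where $c_*\in[\frac12,1]$ is such that $N:=\int_0^1dx/s$ is an integer. For $j\in\Z$ define $x_j$ by $\int_0^{x_j}dx/s=j$, and write $m_j,s_j,d_j$ for the values at $x_j$. The $j$-th vortex has charge and size
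\[
q_j:=m_js_j,\qquad a_j:=m_j^{7/4}s_j .
\]
By (W1),
\begin{equation}\label{uniform}
\frac{m(y)}{m(x)},\ \frac{s(y)}{s(x)}=1+O\big(m(x)^{-27}|x-y|\big)\qquad\text{if }|x-y|\le d(x)^2 .
\end{equation}
Fix an even $\chi\in C_c^\infty((-\frac34,\frac34);[0,1])$ with $\sum_{l\in\Z}\chi(\cdot+l)=1$, and set
\[
x_{jk}:=|x_k-x_j|,\qquad F_{jk}:=q_jq_k\chi(x_{jk})x_{jk}^{-2}.
\]
We only consider pairs with $0<x_{jk}<\frac34$. A pair $j<k$ is \emph{short} if $x_{jk}\le d_j^{10}$, and \emph{long} otherwise. The short pairs transmit a force close to one across every point, and the long pairs are negligible.

\begin{lemma}\label{L:chain}
For all $x\in\R$, $j\in\Z$ and $r\in(0,1]$,
\begin{gather}
S(x):=\sum_{\text{short},\ x_j\le x<x_k}F_{jk}=1+O(m(x)),\label{stress}\\
\sum_{k:\ \{j,k\}\text{ long}}F_{jk}\,x_{jk}^{-2\gamma}\min(r,x_{jk})\le Cq_jr^{2\gamma}.\label{long}
\end{gather}
\end{lemma}

\begin{proof}
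There are $l$ pairs across $x$ with $k-j=l$. By \eqref{uniform}, each short one has $F_{jk}=m^2l^{-2}(1+O(m^3))$. Hence $S=m^2(\log(d^{10}/s)+O(1))=1+O(m^2\log\frac1m)$.

Long pairs have $x_{jk}\ge cd_j^{10}$. If $r'\ge cd_j^{10}$, then (W1) gives $m\le C(r')^{1/250}=C(r')^{4\gamma}$ on $B_{4r'}(x_j)$. The indices with $r'\le x_{jk}\le2r'$ thus contribute at most $Cq_j(r')^{2\gamma}\min(r/r',1)$ to \eqref{long}. Sum over dyadic $r'$.
\end{proof}

\section{Proof of the main theorems}

\begin{proof}[Proof of Theorem \ref{T:viscous}]
Let $\theta_n$ be as in Theorem \ref{T:inviscid}. If $\theta^\nu$ is a smooth solution of \eqref{SQGnu}, the usual energy estimate for $v=\theta^\nu-\theta_n$ reads
\[
\frac d{dt}\|v\|_{H^3}\le C\big(\|\theta_n\|_{H^4}+\|v\|_{H^3}\big)\|v\|_{H^3}+C\nu\|\theta_n\|_{H^4}.
\]
Hence there are a mollification of $\theta_n(0)$ and a sequence $\nu_n\downarrow0$ such that the solution with this datum satisfies $\|v\|_{H^3}\le\frac1n$ on $[0,n]$ whenever $\nu\le\nu_n$. Take this datum as $\theta_0^\nu$ for $\nu\in(\nu_{n+1},\nu_n]$.
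\end{proof}

\subsection{Chains in complex time}
Let $T\ge1$ and let $D\subset\CC$ be the closed square with vertices $0$, $T$ and $\frac T2(1\pm i)$. A \emph{chain} is a family of continuous maps $z_j:D\to\CC^2$, holomorphic in the interior and real on $[0,T]$, with $z_{j+N}=z_j+1$. Chains form an affine Banach space under the supremum norm. We denote by $z^0$ the constant chain $z^0_j=x_j$. Let $Z(x,t)$ be the piecewise affine function with $Z(x_j,t)=z_j(t)$, and set
\[
A_{jk}:=\frac{z_k-z_j}{x_k-x_j}.
\]
A \emph{centre} is a triple $(x,r,t)$ with $s(x)\le r\le1$ and $t\in D$. To it we attach
\begin{gather*}
A:=\frac{Z(x+r,t)-Z(x-r,t)}{2r},\qquad L:=\log\frac{2r}{s(x)},\qquad p:=m(x)^2L,\qquad\tau:=\frac{|A|^3r\mu(B_r(x))}p,\\
b:=\min\Big(1,\frac\tau{|t|},\frac r{d(x)}\Big)^\gamma,\qquad w:=r^\gamma+\frac{m(x)^3}L+b\le3 .
\end{gather*}
Here $p$ is the stiffness of the chain at scale $r$ and $\tau$ is the corresponding time scale. The three terms in $w$ account for the long pairs, the finite size of the cores and the roughness at $t=0$.

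Let $\omega=\omega(z)$ be the least constant such that, for every centre,
\begin{equation}\label{omega}
\big|A^{-1}\big(Z(x',t')-Z(x,t)\big)-(x'-x)\big|\le\omega wr\qquad\text{if }|x'-x|\le2r,\ |t'-t|\le\tau,\ t'\in D .
\end{equation}
We set $\omega=\infty$ if some $A$ is not invertible.

\begin{lemma}\label{L:geometry}
There is $\omega_0>0$ such that every chain with $\omega\le\omega_0$ has the following properties.
\begin{itemize}
\item[(i)] $cR^{3/2}\le\tau(x,Rr,t)/\tau(x,r,t)\le CR^{5/2}$ for $1\le R\le1/r$. In particular $\tau\le C\delta^4$.
\item[(ii)] $|\log A|\le C\omega\log\big(2/\max(r,d(x))\big)$ and $|\log A|\le C\omega\log(2+\delta/|t|)$.
\item[(iii)] $A=Y(1+O(\omega))$ for some $Y\in\R^2\setminus\{0\}$.
\item[(iv)] Let $W:=w+m(x)^3\log\frac1{m(x)}$, so that $W^2\le Cw$. If $A'$ belongs to a centre with $|x'-x|\le Rr$, $r'\le Rr$ and $|t'-t|\le R\tau$, then
\[
\Big|\log\frac{A'}A\Big|\le C_R\,\omega\min\Big\{w\log^2\Big(2+\frac r{r'}\Big),\ W\log\Big(2+\min\Big(\frac\tau{|t'|},\frac r{d(x')}\Big)\Big)\Big\}.
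\]
\item[(v)] For a short pair, $A_{jk}=Z_x(x)\big(1+O(\omega m_j^{1/5})\big)$ for a.e. $x\in(x_j,x_k)$.
\end{itemize}
In {\rm(ii)--(iv)} the quotient at a centre $(x_j,r,t)$ may be replaced by $A_{jk}(t)$ if $x_{jk}\approx r$.
\end{lemma}

\begin{proof}
By \eqref{omega}, any difference quotient of $Z$ over a length at least $r/4$ inside the cylinder of a centre equals $A(1+O(\omega w))$. Also $A=1$ when $r=1$. Each estimate is therefore obtained by adding the values of $w$ along dyadic radii.

From $r$ to $Rr$, the norm $|A|$ changes by a factor at most $CR^{C\omega}$, and $p$ grows by a factor at most $C\log2R$. With (W2) this gives (i). Consequently the dyadic sums of the three terms of $w$ over the radii below $r$ are bounded by
\begin{equation}\label{dini}
Cr^\gamma,\qquad Cm^3\log\frac1m,\qquad Cb\log\Big(2+\min\Big(\frac\tau{|t|},\frac rd\Big)\Big).
\end{equation}
Together with $w\leq3$, this proves (ii) and (v).

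For (iii), double the radius until $\tau\ge|t|$ or the radius reaches $1$. By \eqref{dini} this changes $A$ by a factor $1+O(\omega)$. In the second case the new quotient is $1$. In the first case the new cylinder contains the time $0$, at which $Z$ is real.

For (iv), pass from $(x,r,t)$ to $(x',\max(r,s(x')),t')$ through a common cylinder of radius $C_Rr$, or through the radius $1$. If $Rr\le d(x)^2$, then $m$ and $p$ at the two centres are comparable by \eqref{uniform}. Otherwise $p\approx_R1$ at both centres and $m(x')\le C_Rr^{1/50}$. Thus the two time scales are comparable, and the new values of $b,w,W$ are at most $C_R$ times the old ones. Now descend to the radius $r'$. The second bound follows from \eqref{dini}. The first follows because the weight at an intermediate radius $r''$ is at most $C_Rw\log(2+r/r'')$.
\end{proof}

We decrease $\omega_0$ so that all these quotients are almost real and, by (ii),
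\begin{equation}\label{distortion}
|A^{\pm1}-1|+|P(A)^{\pm1}-1|\le C\omega\max(r,d(x))^{-\gamma}.
\end{equation}
Note that $d^{-\gamma}=m^{-1/40}$. For $\lambda\in[0,1]$ we consider the system
\begin{equation}\label{ode}
q_j\dot z_j=J\sum_{k\ne j}\operatorname{sgn}(k-j)F_{jk}B_{jk},\qquad B_{jk}:=P(A_{jk})-1+\lambda+\lambda R_{jk},
\end{equation}
with the $2N$ real boundary conditions
\begin{equation}\label{bc}
g_\lambda(x_j)|A_{j,j+1}(0)|\ \text{ and }\ |A_{j,j+1}(T)|\ \text{ do not depend on }j,\qquad\sum_{j=1}^Nq_j(z_j(0)-x_j)=0 .
\end{equation}
For $\lambda=1$, \eqref{ode} is the point vortex system with a correction $R_{jk}$. The next proposition defines this correction so that the system is exact.

\begin{proposition}[Cores]\label{P:cores}
Let $\omega_0$ be small enough. To every chain with $\omega(z)\le\omega_0$ and $\|z-z^0\|_\infty\le4\omega_0$ one can associate functions $R_{jk}=R_{kj}=R_{j+N,k+N}$ with the following properties. They are continuous on $D$, holomorphic in the interior and real on $[0,T]$. They depend continuously on $z$ and satisfy
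\begin{equation}\label{R}
|R_{jk}|\le C,\qquad|R_{jk}|\le Cx_{jk}^2+Cm_j^{3.4}(k-j)^{-2}\quad\text{if }x_{jk}\le d_j^2 .
\end{equation}
If $z$ solves \eqref{ode} with $\lambda=1$, then \eqref{SQG} has a classical solution on $[0,T]$ with
\begin{equation}\label{rho}
\rho(t,x)=\sum_{j=1}^N\frac{q_j}{a_j^2}\,\Theta_j\Big(t,\frac{x-z_j(t)}{a_j}\Big),
\end{equation}
where the $\Theta_j$ are probability densities supported in $B_3$, of norm at most $C$ in $C^0([0,T];H^4)$.
\end{proposition}

\begin{proposition}[A priori estimate]\label{P:apriori}
There is an absolute constant $\eps_0\in(0,\omega_0]$ such that, if $\delta\le\eps_0$, every solution of \eqref{ode}--\eqref{bc} with $\omega\le\eps_0$ satisfies $\eps_0\omega\le\lambda\delta$.
\end{proposition}

These are proved in Sections \ref{S:cores} and \ref{S:apriori}. We first use them to prove the inviscid theorem.

\subsection{Proof of Theorem \ref{T:inviscid}}

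\step{1} existence of the chain.

Let $\delta<\eps_0^2$ and $\mathcal U:=\{\omega<\eps_0,\ \|z-z^0\|_\infty<4\eps_0\}$. This set is bounded and open, and $\omega\le\eps_0$ on its closure by \eqref{distortion}. Write \eqref{bc} as $\mathcal B_\lambda(z)=0\in\R^{2N}$, and \eqref{ode} as $\dot z=\mathcal V_\lambda(z)$. Solutions are the fixed points of
\[
z\mapsto z(0)-\mathcal B_\lambda(z)+\int_0^t\mathcal V_\lambda(z)\,dt',
\]
which is a compact homotopy on $\overline{\mathcal U}$.

The sum in \eqref{bc} is conserved by \eqref{ode}. So \eqref{omega} with $r=1$ shows that solutions satisfy $\|z-z^0\|_\infty\le3\omega$. By Proposition \ref{P:apriori} there is no fixed point on $\partial\mathcal U$, and $z^0$ is the only one for $\lambda=0$.

The linearization at $z^0$, for the perturbation $\xi+J\eta$, is
\[
\dot\xi=\mathcal A\eta,\qquad\dot\eta=2\mathcal A\xi,\qquad(\mathcal A\xi)_j:=\frac1{q_j}\sum_k\frac{F_{jk}}{x_{jk}}(\xi_j-\xi_k).
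\]
The operator $\mathcal A$ is symmetric and nonnegative for the weights $q_j$, and its kernel consists of the constants. By periodicity, the linearized boundary conditions give $\xi(0)=\xi(T)=0$ and $\sum q_j\eta_j=0$. Since $\ddot\xi=2\mathcal A^2\xi$, we get $\xi=0$ and then $\eta=0$. The Leray--Schauder degree is therefore $\pm1$, and there is a solution for $\lambda=1$. It satisfies $\omega+\|z-z^0\|_\infty\le C\delta$.

We apply this with the weights $m_n,g_{\lambda,n}$ and $T=n$. Let $\rho_n$ and $\theta_n$ be the solutions given by \eqref{rho}. Since $\int\rho_n\le C\delta^4$, we have $\theta_n\ge-1$. By Lemma \ref{L:geometry}(ii),
\begin{equation}\label{straight}
|\log Z_x(x,t)|\le C\delta\log(2+\delta/t)\qquad\text{for }0<t\le n .
\end{equation}

\step{2} compactness of the data.

Split $\rho_n=\rho_n^{\le\kappa}+\rho_n^{>\kappa}$ according to whether $m_j\le\kappa$ or $m_j>\kappa$. Then $\|\rho_n^{\le\kappa}\|_{L^1}\le C\kappa$. For fixed $\kappa$, the part $\rho_n^{>\kappa}$ is bounded in $H^4$ uniformly in $n$ and $t$.

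There are three contributions to $\mathcal E$. The $j$-th core with itself gives $O(q_j^2/a_j)=O(m_j^{1/4}s_j)$. The long pairs containing $j$ give $O(q_j)$, by \eqref{distortion} and \eqref{long} with $r=1$. A short pair gives $2F_{jk}x_{jk}|A_{jk}|^{-1}(1+O(m_j))$. By \eqref{stress} and Lemma \ref{L:geometry}(v), with integrals over one period,
\begin{gather}
c\int_{\{m\le\kappa/2\}}\frac{dx}{|Z_x|}-C\kappa\le\mathcal E(\rho_n^{\le\kappa})\le C\int_{\{m\le2\kappa\}}\frac{dx}{|Z_x|}+C\kappa^{1/4},\label{fine}\\
\mathcal E(\rho_n^{>\kappa})\le C\int_{\{m>\kappa/2\}}\frac{dx}{|Z_x|}+C\delta .\label{coarse}
\end{gather}
Take $\kappa=2\delta^4$ in \eqref{fine}. At $t=1$, \eqref{straight} shows that the conserved quantity $\mathcal E(\rho_n)$ is comparable to $1$. At $t=0$ we deduce $\int|Z_x|^{-1}dx\le C$, and so $|Z_x(\cdot,0)|^{-1}\le Cg_{1,n}$ by \eqref{bc}. Now \eqref{fine} and (W4) give
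\[
\lim_{\kappa\to0}\sup_n\mathcal E\big(\rho_n^{\le\kappa}(0)\big)=0 .
\]
Hence $\{\theta_n(0)\}_n$ is precompact in $L^1\cap\ham$. For each $t$, the sequence $\{\rho_n(t)\}_n$ is precompact in $L^1$. The maps $t\mapsto\int\rho_n\varphi$ are uniformly Lipschitz by the continuity of $\mathcal N_\varphi$. Along a subsequence, $\theta_n(0)\to\theta_0$ strongly and $\rho_n(t)\to\rho(t)$ in $L^1$ for all $t$. Then $\theta_n(t)\rightharpoonup\theta(t)$ in $\ham$.

\step{3} proof of (a) and (b).

Fix $t>0$. Along a further subsequence, $\rho_n^{>\kappa}(t)\to\rho^\kappa$ in $H^3$ for every $\kappa\in\{2^{-l}\}_l$, and $\rho^\kappa\uparrow\rho(t)$ as $\kappa\to0$. Since $G$ is bounded from below, dominated convergence gives $\mathcal E(\rho(t)-\rho^\kappa)\to0$. For the same reason
\[
\mathcal E(\rho_n^{>\kappa})\le\mathcal E(\rho_n)-\mathcal E(\rho_n^{\le\kappa})+C\kappa .
\]
Let $n\to\infty$ and then $\kappa\to0$. By \eqref{straight}, \eqref{fine}, \eqref{coarse} and (W4),
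\[
\mathcal E(\rho(t))\le\mathcal E(\rho(0))-c\Big(2+\frac\delta t\Big)^{-C\delta}|K|,\qquad\mathcal E(\rho(t))\le C(1-|K|)+C\delta\quad\text{if }t\ge\delta .
\]
The first inequality proves (a). Since $\mathcal E(\rho(0))\ge c$, the second proves (b) if $1-|K|$ and $\delta$ are small in terms of $\eps$.

\step{4} proof of (c).

Since $0<|K|<1$, there is $\phi\in C^\infty(\R/\Z)$ with $\int_{K^c}\phi'=1$. It depends only on $K$. Let $\varphi\in C^\infty(\T^2)$ equal $\phi(y_1)y_2$ at the points $(y_1,y_2)$ with $|y_2|\le\frac14$, and let $t\ge1$.

We evaluate \eqref{nonlin} on $\rho_n^{>\kappa}(t)$. Its kernel is $O_\phi(|x-y|^{-1})$, so self-interactions and long pairs contribute $O_\phi(\delta)$. By \eqref{straight} and $|z_j-x_j|\le C\delta$, a short pair contributes $-2\pi F_{jk}x_{jk}(\phi'(x_j)+O_\phi(\delta))$. Use \eqref{stress}, and let $n\to\infty$ and then $\kappa\to0$. Both limits are strong in $\ham$, so by (W4)
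\[
\mathcal N_\varphi(\theta(t))=-2\pi\int_{K^c}\phi'\,dx+O_\phi(\delta)=-2\pi+O_\phi(\delta).
\]
On the other hand $|\langle\theta(t),\varphi\rangle|\le C_\phi\delta^4$. If $\delta$ is small in terms of $\phi$, Definition \ref{D:weak} fails for the product of $\varphi$ with a fixed bump function supported in $1<t<2$. \qed

\subsection{Proof of Proposition \ref{P:cores}}\label{S:cores}

\step{1} the equation for one core.

Fix a smooth, radially nonincreasing probability density $\Theta$ on $\R^2$, constant on $B_1$ and supported in $\overline B_2$. Use polar coordinates $(r,\alpha)$ for $y\in\R^2$. Let $\mathsf E$ be the space of complex $H^4$ functions on $\{\frac12<r<3\}$ with zero mean on each circle, with a rotation invariant Hilbert norm. Fix $\chi_0\in C_c^\infty(\frac12,3)$ equal to $1$ on $[1,2]$. For small $f\in\mathsf E$ set
\begin{gather*}
X_f(y):=y\Big(1+\frac{2\chi_0f}r\Big)^{\frac12},\qquad\mathsf c(f):=\int X_f\,\Theta\det DX_f\,dy,\\
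\langle\Phi\rangle_f:=\int\Phi\big(X_f-\mathsf c(f)\big)\,\Theta\det DX_f\,dy .
\end{gather*}
Since $\det DX_f=1+r^{-1}\partial_r(r\chi_0f)$, we have $\langle1\rangle_f=1$ and $\langle y\rangle_f=0$. For real $f$ let
\[
\Theta_f:=\Theta\circ X_f^{-1},\qquad\psi_f:=|y|^{-1}*\Theta_f,\qquad\Psi(f):=\psi_f\circ X_f .
\]
The level curves of $\Theta_f$ are polar graphs. Thus $\Theta_f$ is transported by a field $\nabla^\perp\psi$ as soon as
\begin{equation}\label{level}
r\,\partial_tf=-\partial_\alpha(\psi\circ X_f)\qquad\text{for }1\le r\le2 .
\end{equation}

The map $\Psi$ extends holomorphically from a ball of $\mathsf E$ to $H^4$ of the annulus, by the usual flattening argument \cite{NR}. Indeed, extend $X_f-\mathrm{id}$ linearly to $Y\in H^{9/2}(\R^3_+)$, and pull back the Newtonian potential of $\Theta_f$ by $(y,y_3)\mapsto(y+Y,y_3)$. This gives the Neumann problem
\[
\operatorname{div}(M\nabla U)=0,\qquad-e_3\cdot M\nabla U\big|_{y_3=0}=2\pi\Theta\det DX_f .
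\]
Both $M-I\in H^{7/2}$ and the compactly supported datum in $H^3$ are holomorphic in $f$. As $H^{7/2}$ is an algebra, a Neumann series around $M=I$ gives $\nabla U\in H^{7/2}$, holomorphic in $f$. The trace of $U$ is $\Psi(f)$.

Let $\Omega:=-\psi_0'(r)/r$ and
\[
\mathcal H(f):=-\frac1r\big(\Psi(f)-\mathsf c(f)\cdot X_f\big)+(1-\chi_0)\Omega f .
\]
This map commutes with rotations, so $\partial_\alpha\mathcal H(f)=\mathcal H'(f)\partial_\alpha f$. Its derivative at $0$ is
\[
\mathcal Mf:=\Omega f-\frac1r\int\frac{|\Theta'|f(y')}{|y-y'|}\,dy'+\frac yr\cdot\int y'|\Theta'|f(y')\,dy' .
\]

\step{2} the linear problem.

We claim that the spectrum of the bounded operator $\mathcal M$ on $\mathsf E$ lies in $(0,\infty)$. Copson's formula \cite{Cop}
\[
k_l(r,r'):=\int_0^{2\pi}\frac{\cos l\alpha\,d\alpha}{|r-r'e^{i\alpha}|}=\frac4{(rr')^l}\int_0^{\min(r,r')}\frac{v^{2l}\,dv}{\sqrt{(r^2-v^2)(r'^2-v^2)}}
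\]
shows that $0<k_l<k_1$ for $l\ge2$. Differentiating $\psi_0$ gives $r\Omega=\int k_1|\Theta'(r')|r'dr'>0$.

Since $\mathcal M-\Omega$ is compact, a spectral point outside the closed range of $\Omega$ is an eigenvalue. Its eigenfunction cannot vanish identically on $\{\Theta'\ne0\}$. The operator $\mathcal M$ is symmetric for the weight $r|\Theta'|\,dy$. On $f(r)e^{il\alpha}$, the quadratic form of its first two terms is a positive multiple of
\[
\iint\Big(k_1\big(|f(r)|^2+|f(r')|^2\big)-2k_{|l|}\operatorname{Re}f(r)\overline{f(r')}\Big)rr'|\Theta'(r)\Theta'(r')|\,drdr' .
\]
This is positive unless $|l|=1$ and $f$ is constant on $\{\Theta'\ne0\}$. The form of the third term is nonnegative, and it is positive in that case. The claim follows. By the holomorphic functional calculus,
\begin{equation}\label{decay}
\|e^{i\vartheta\mathcal M}\|\le Ce^{-c|\vartheta|}\qquad\text{if }\operatorname{Im}\vartheta\ge|\vartheta|/2 .
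\end{equation}

Let $D'$ be a dilate of $D$ by a factor at least one. Consider the continuous maps $D'\to\mathsf E$ which are holomorphic inside. Let $\mathcal Y$ be their completion for the norm $\sup_I\|h\|_{L^2(I;\mathsf E)}$, where $I$ runs over the arcs of $\partial D'$ of length one. Let $\mathcal X$ consist of those maps $f$ with $\partial_\alpha f\in\mathcal Y$, normed by $\sup_{D'}\|f\|_{\mathsf E}+\|\partial_\alpha f\|_{\mathcal Y}$. We solve $\partial_tf=\mathcal M\partial_\alpha f+h$ on the angular mode $l\ne0$ by
\[
f_l(t):=\int_{t_l}^te^{il(t-t')\mathcal M}h_l(t')\,dt',
\]
where $t_l$ is the bottom vertex of $D'$ if $l>0$ and the top vertex if $l<0$.

On both boundary paths from $t_l$ to the opposite vertex, \eqref{decay} bounds the kernel by $Ce^{-c|l||t-t'|}$. Apply the Young and Cauchy--Schwarz inequalities to $h$ restricted to a unit arc, sum the squares over $l$, and then sum over the arcs. With the maximum principle this gives
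\begin{equation}\label{maxreg}
\|f\|_{\mathcal X}\le C\|h\|_{\mathcal Y},
\end{equation}
with $C$ independent of the size of $D'$.

\step{3} coupling the cores.

For the $j$-th core we measure lengths in units of $a_j$ and time in units of $a_j^3/q_j\le1$. Given small $f_k=f_{k+N}$, its external stream function is
\[
\Phi_j(y):=\frac{a_j}{q_j}\sum_kq_k\chi(x_{jk})\big\langle G_{jk}(z_j+a_jy-z_k-a_k\,\cdot\,)\big\rangle_{f_k}.
\]
Here $G_{jk}$ is the holomorphic extension of $G$ if $k\ne j$, and of $G-|\cdot|^{-1}$ if $k=j$.

The point $z_k-z_j$ is almost real, and $|z_k-z_j|\ge c\max(m_j,m_k)^{1/40}x_{jk}\gg a_j+a_k$ by \eqref{distortion}. Hence $\Phi_j$ is holomorphic in $|y|<10$ and in the $f_k$, and
\begin{equation}\label{tidal}
|\nabla^2\Phi_j|\le C\frac{a_j^3}{q_j}\,m_j^{-3/40}\Big(\frac{q_j}{s_j^3}+d_j^{-6}\Big)\le Cm_j^5 .
\end{equation}
The two terms come from $x_{jk}\le d_j^2$ and $x_{jk}>d_j^2$. Let $V_j:=\langle\nabla\Phi_j\rangle_{f_j}$, so that $|\nabla\Phi_j-V_j|\le Cm_j^5$. We solve
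\begin{equation}\label{coreeq}
\partial_tf_j=\mathcal H'(f_j)\partial_\alpha f_j-\frac1r\big(\nabla\Phi_j(X_{f_j}-\mathsf c(f_j))-V_j\big)\cdot\partial_\alpha X_{f_j}.
\end{equation}
The right-hand side is an angular derivative, so it has zero mean on circles. It equals $\mathcal M\partial_\alpha f_j+h_j$, where $h_j$ is affine in $\partial_\alpha f_j$ with coefficients that are holomorphic in $(f_k)_k$ for the norm $\max_k\|f_k\|_{\mathsf E}$.

On the ball $\max_k\|f_k\|_{\mathcal X}\le r_0$, \eqref{tidal} and Cauchy's estimates give $\|h_j\|_{\mathcal Y}\le C(r_0^2+\delta)$, with Lipschitz constant $C(r_0+\delta)$. For a small absolute $r_0$, \eqref{maxreg} and the contraction principle give a solution. It depends continuously on $z$. By uniqueness of the fixed point it is real for real $t$.

\step{4} conclusion.

For $j<k$ define $R_{jk}$ by
\[
P(A_{jk})+R_{jk}=-x_{jk}^2\big\langle\big\langle\nabla G(z_k+a_ky'-z_j-a_jy)\big\rangle\big\rangle,
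\]
where $y$ is averaged with $f_j$ and $y'$ with $f_k$. The first moments vanish, so Taylor's formula gives
\[
|R_{jk}|\le Cx_{jk}^2\Big(1+\frac{a_j^2+a_k^2}{|z_k-z_j|^4}\Big),
\]
which implies \eqref{R}.

Now let $t$ be real and suppose that \eqref{ode} holds with $\lambda=1$. Since $\nabla G_{jj}$ is odd, this means $\dot z_j=V_j^\perp$ in the units of the $j$-th core. Write $\mathsf c=\mathsf c(f_j)$. By \eqref{level} and \eqref{coreeq}, the density $\Theta_{f_j}$ is transported by
\[
\nabla^\perp\psi_{f_j}(y)+\nabla^\perp\Phi_j(y-\mathsf c)-V_j^\perp-\mathsf c^\perp .
\]
Integrating this field against $\Theta_{f_j}$ gives $\dot{\mathsf c}=-\mathsf c^\perp$. The physical point $z_j+a_j(y-\mathsf c)$ therefore moves with velocity $\nabla^\perp\psi_{f_j}(y)+\nabla^\perp\Phi_j(y-\mathsf c)$ in core units. This is the velocity $\nabla^\perp G*\rho$ generated by \eqref{rho} with $\Theta_j:=\Theta_{f_j}(\cdot+\mathsf c)$. \qed

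\subsection{Proof of Proposition \ref{P:apriori}}\label{S:apriori}

If the statement fails, there is a sequence of weights, times $T\geq1$ and solutions with $\omega>0$ and
\begin{equation}\label{contra}
\delta\to0,\qquad\omega\to0,\qquad(\omega+\lambda)\delta=o(\omega).
\end{equation}
We omit the index and pass to subsequences freely. Given any sequence of centres $(\bar x,r,\bar t)$, with associated $A,L,p,\tau,w,W$, set
\[
\zeta(y,\vartheta):=\frac{A^{-1}\big(Z(\bar x+ry,\bar t+\tau\vartheta)-Z(\bar x,\bar t)\big)-ry}{\omega wr}=:\xi+J\eta .
\]
We prove that $\zeta\to0$ uniformly on bounded sets. This is a contradiction, because $\sup_{|y|\le2,|\vartheta|\le1}|\zeta|=1$ at a centre where \eqref{omega} is sharp.

If $\bar t$ stays within $O(\tau)$ of $0$ or of $T$, we may assume that $\bar t$ equals that endpoint. Indeed the two centres have comparable $\tau$ and $w$, so the claim for one implies the claim for the other. Since $\tau\to0$, the sets $(D-\bar t)/\tau$ converge to a set $D_\infty$ which is the plane, a half-plane or a quadrant.

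We write $\bar m,\bar s,\bar d$ for the values at $\bar x$, and
\[
h:=\bar s/r,\qquad y_j:=(x_j-\bar x)/r,\qquad\zeta_j:=\zeta(y_j,\cdot),\qquad e_{jk}:=\frac{A_{jk}}A-1=\omega w\,\frac{\zeta_k-\zeta_j}{y_k-y_j}.
\]
The \emph{window} is the region $|x-\bar x|=O(r)$. From now on constants may depend on its size, on a test function and on a compact set of times $\vartheta$. By \eqref{distortion} and \eqref{R}, for $x_j$ in the window,
\begin{equation}\label{crude}
|A^{\pm1}|+|P(A)^{-1}|\le C\min\big(r^{-\gamma},m_j^{-1/40}\big),\qquad|B_{jk}|\le C(\omega+\lambda)\max(x_{jk},d_j)^{-\gamma}.
\end{equation}

\step{1} compactness.

By Lemma \ref{L:geometry}(i), $w(\bar x,Rr,\bar t)\le CR^{5\gamma/2}w$. Hence, for $1\le R\le1/r$,
\begin{equation}\label{up}
|\log(A(\bar x,Rr,\bar t)/A)|\le C\omega\min\big(wR^{5\gamma/2},\log2R\big).
\end{equation}
We apply \eqref{omega} at the radius $Rr$ if $Rr\le1$, and use $|Z-x|\le3\omega$ and $w\ge r^\gamma$ otherwise. This gives
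\begin{equation}\label{growth}
|\zeta(y,\vartheta)|\le C\big(1+|y|+|\vartheta|^{2/3}\big)^{1+3\gamma}.
\end{equation}

Suppose $h\to0$. Then $s/r\to0$ uniformly in the window. Fix $\kappa\in(0,1)$ and apply \eqref{omega} at the radius $\kappa r$. By Lemma \ref{L:geometry}(i) and (iv), on bounded sets $\zeta$ oscillates by at most $C\kappa\log^2(2/\kappa)$ over distances $\kappa$ in $y$ and $c\kappa^{5/2}$ in $\vartheta$. If instead $h$ has a positive limit, the $y_j$ converge to a lattice, and Step 2 below shows that each $\partial_\vartheta\zeta_j$ is bounded on bounded sets.

In both cases $\zeta$ converges uniformly on bounded sets to a continuous function on $\R\times D_\infty$, which is holomorphic in $\vartheta$ in the interior. If $h\to0$, the measures $\mu(B_r(\bar x))^{-1}\sum_jq_j\delta_{y_j}$ converge to a measure $\mu_\infty$ which satisfies (W2).

\step{2} the limit equation.

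We show that the limit satisfies, in the interior of $D_\infty$,
\begin{equation}\label{limit}
\partial_\vartheta\xi=\mathcal L\eta,\qquad\partial_\vartheta\eta=2\mathcal L\xi .
\end{equation}
If $h\to0$, the operator is defined by $(\mathcal Lv)\,\mu_\infty=-v_{yy}$. Otherwise $(\mathcal Lv)_j$ is a positive multiple of $\sum_{l\ne0}(v_j-v_{j+l})|l|^{-3}$.

For a finitely supported sequence $\phi_j$, \eqref{ode}, the definition of $\tau$ and Lemma \ref{L:geometry}(iii) give
\begin{equation}\label{weak}
(1+o(1))\,\partial_\vartheta\sum_j\frac{q_j\phi_j\zeta_j}{\mu(B_r(\bar x))}=-\frac J{\omega wp}\sum_{j<k}F_{jk}(\phi_k-\phi_j)\frac{B_{jk}}{P(A)} .
\end{equation}
So contributions of size $o(\omega wp)$ to the last sum are negligible. We use
\begin{equation}\label{split}
\frac{B_{jk}}{P(A)}=\big(P(1+e_{jk})-1\big)+\frac{P(A)-1+\lambda}{P(A)}+\frac{\lambda R_{jk}}{P(A)} .
\end{equation}
The middle term does not depend on $j,k$ and is $O((\omega+\lambda)r^{-\gamma})$. By Lemma \ref{L:geometry}(iv), $|e_{jk}|\le C\omega W$ for pairs in the window, on compact subsets of the interior of $D_\infty$. If $r/\bar d\to0$, this holds on bounded sets up to the boundary, and so do the estimates below. Let $\phi\in C_c^\infty(\R)$.

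\emph{Case $r\ge\bar d^{\,5}$.} Here $h\to0$, $p\to1$, $W\le Cw$, and $m\le C\delta^2r^{4\gamma}$ in the window. Take $\phi_j=\phi(y_j)$.

By \eqref{long} and \eqref{crude}, the long pairs contribute $O((\omega+\lambda)\delta^4r^\gamma)$. On short pairs we have $\sum F_{jk}|\phi_k-\phi_j|\le C$ and, by \eqref{stress},
\[
\sum_{\text{short}}F_{jk}(\phi_k-\phi_j)=\int\phi'(y)\big(S(\bar x+ry)-1\big)dy=O(\delta^2r^{4\gamma}).
\]
So the middle term of \eqref{split} contributes $O((\omega+\lambda)\delta^2r^{3\gamma})$. By \eqref{R} the last term contributes $O(\lambda\delta^2r^{4\gamma})$. The nonlinear part of the first term contributes $O(\omega^2w^2)$. All of these are negligible by \eqref{contra}.

Short pairs have length $o(r)$ and $\zeta_y$ is bounded. Thus the linear part satisfies
\[
\frac1{\omega w}\sum_{\text{short}}F_{jk}(\phi_k-\phi_j)e_{jk}=\sum_{\text{short}}F_{jk}\frac{\phi_k-\phi_j}{y_k-y_j}\int_{y_j}^{y_k}\zeta_y\,dy=-\int\phi''\zeta\,dy+o(1).
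\]
Since $-JP'(1)(\xi+J\eta)=\eta+2J\xi$, we obtain \eqref{limit}.

\emph{Case $r<\bar d^{\,5}$.} Take $\phi_j=\phi(h(j-j_0))$, where $x_{j_0}$ is closest to $\bar x$. Call a pair \emph{near} if $k-j\le l_*:=\sqrt r/\bar s$. By \eqref{uniform}, the near pairs in \eqref{weak} satisfy
\[
F_{jk}=\frac{\bar m^2}{(k-j)^2}\big(1+O(r^{1/4})\big),\qquad y_k-y_j=h(k-j)\big(1+O(r^{1/4})\big).
\]
Since $\sum_j|\phi_{j+l}-\phi_j|\le C\min(l,1/h)$, the sum of $F_{jk}|\phi_k-\phi_j|$ over the near pairs is $O(p)$. Over the near pairs with $x_{jk}\approx Rr$, $R\ge1$, it is $O(p/R)$. Over the pairs which are not near it is $O(\sqrt r)$.

By \eqref{crude}, we may drop the pairs which are not near, the errors $O(r^{1/4})$ and the term $Cx_{jk}^2$ in \eqref{R}, at a total cost $O((\omega+\lambda)r^{1/5})$. This is negligible, because $r^{1/5}\le\bar m^3r^\gamma\le C\delta wp$.

After this simplification the middle term of \eqref{split} contributes exactly zero. The last term contributes $O(\lambda\bar m^{5.3})$, which is negligible because $wp\ge\bar m^5$. Consider the nonlinear part of the first term. It is $O(\omega^2W^2)=O(\omega^2w)$ in the window. By \eqref{omega} and \eqref{up}, it is $O(\omega^2w^2R^{6\gamma})$ when $x_{jk}\approx Rr$. It is therefore negligible too.

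The linear part, divided by $\omega wp$, is $P'(1)$ applied to
\[
\frac1{hL}\sum_j\zeta_j\sum_{0<|l|\le l_*}\frac{\phi_j-\phi_{j+l}}{|l|^3},\qquad L=\log\frac2h .
\]
If $h$ has a positive limit, this and \eqref{growth} give \eqref{limit} and the bound on $\partial_\vartheta\zeta_j$ used in Step 1. If $h\to0$, the inner sum is $-h^2L\phi''(y)+O(h^2(1+|y|)^{-3})$ at $y=h(j-j_0)$. The expression then tends to $-\int\phi''\zeta\,dy$, and \eqref{limit} follows.

\step{3} if $\bar t\in\{0,T\}$, the limit $\xi(\cdot,0)$ is affine.

Here $A$ is real, and so is $\zeta$ for real $\vartheta$. Suppose first that $\bar t=T$, or that $\bar t=0$ and $r/\bar d\to0$. By Lemma \ref{L:geometry}(iv), at $\vartheta=0$ we have in the window
\[
|Z_x|/|A|=1+\omega w\,\xi_y+O(\omega^2w).
\]
By \eqref{bc} the left-hand side is constant if $\bar t=T$. If $\bar t=0$, then by \eqref{bc} and (W1) it is constant up to $O(\lambda\delta r/\bar d)=o(\omega w)$. The claim follows.

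It remains to treat $\bar t=0$ and $r\ge c\bar d$. Then $w\ge c$, and $d\le Cr$ in the window. We use the local conservation of energy, for real times $0\le t\le\vartheta\tau$ with $\vartheta>0$ small and fixed. The constants in the terms $O(\vartheta^{1/3})$ below do not depend on $\vartheta$. With $\phi_j=\phi(y_j)$ let
\[
E(t):=\sum_{\text{short}}F_{jk}x_{jk}\frac{\phi_j+\phi_k}{2|A_{jk}|},\qquad v_{jk}:=\phi_kz_k-\phi_jz_j .
\]
Since $J\dot z_j\cdot\dot z_j=0$, \eqref{ode} gives $\sum_{j<k}F_{jk}B_{jk}\cdot\dot v_{jk}=0$. Therefore
\begin{equation}\label{dE}
\begin{split}
\dot E={}&\sum_{\text{short}}F_{jk}\frac{\phi_k-\phi_j}2P(A_{jk})\cdot(\dot z_j+\dot z_k)+\sum_{\text{long}}F_{jk}B_{jk}\cdot\dot v_{jk}\\
&+\lambda\sum_{\text{short}}F_{jk}R_{jk}\cdot\dot v_{jk}+(\lambda-1)\sum_{\text{short}}F_{jk}\,(1,0)\cdot\dot v_{jk}.
\end{split}
\end{equation}

We first bound the velocities. By Lemma \ref{L:geometry}(iv), all quotients in the window at time $t$ are within a factor $C(\tau/t)^{C\omega}$ of $A$. For $x_j$ in the window, let $r_j\ge s_j$ be the least radius with $\tau(x_j,r_j,t)\ge t$. By Lemma \ref{L:geometry}(i), $r_j\le s_j+Cr(t/\tau)^{2/5}$. The disc of radius $t/2$ around $t$ lies in $D$, so \eqref{omega} and Cauchy's estimate give
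\[
|\dot z_j(t)|\le C\omega|A|(\tau/t)^{C\omega}\,r_j/t .
\]
For $t\le s_j^5$ we use instead $|\dot z_j|\le C(\omega+\lambda)s_j^{-3}$, which follows from \eqref{ode} and \eqref{crude}. Thus, for $0<\vartheta'\le\vartheta$,
\begin{equation}\label{path}
\int_0^{\vartheta'\tau}\Big(\frac\tau t\Big)^{C\omega}|\dot z_j|\,dt\le C\omega|A|r(\vartheta')^{1/3}+C(\omega+\lambda)s_j^{1/2}.
\end{equation}
The last term is $o(\omega|A|r)$, because $s_j^{1/2}\le\delta|A|d_j$.

Cauchy's estimate and Lemma \ref{L:geometry}(ii) also give $|\dot z_k-\dot z_j|\le Cx_{jk}\max(x_{jk},d_j)^{-C\omega}/t$. For a long pair with $x_{jk}\le r$, use this for $t\ge x_{jk}^5\tau$ and \eqref{path} for smaller $t$. For a long pair with $x_{jk}>r$, use only \eqref{path}. For a short pair, use it for $t\ge s_j^5$, noting that $\log(1/s_j)\le Cm_j^{-2}$, and use the bound from \eqref{ode} for smaller $t$. We find
\begin{equation}\label{TV}
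\int_0^{\vartheta\tau}|\dot v_{jk}|\,dt\le\begin{cases}C\min(r,x_{jk})\,x_{jk}^{-\gamma}r^{-\gamma}&\text{for long pairs},\\ Cx_{jk}m_j^{-2.1}&\text{for short pairs}.\end{cases}
\end{equation}

Integrate \eqref{dE} over $[0,\vartheta\tau]$ and multiply by $|A|$. The four terms are estimated as follows.
\begin{itemize}
\item The first is $\omega r(O(\vartheta^{1/3})+o(1))$ by \eqref{path}.
\item The second is $O((\omega+\lambda)\delta^4r)$ by \eqref{long}, \eqref{crude} and \eqref{TV}.
\item The third is $O(\lambda\delta^4r)$ by \eqref{stress}, \eqref{R} and \eqref{TV}.
\item The fourth is $(\lambda-1)|A|\int(S-1)v'\,dx$, where $v$ interpolates the first component of $\phi_j(z_j(\vartheta\tau)-z_j(0))$. By \eqref{omega} and \eqref{distortion}, $|v'|\le C\omega m^{-1/40}$. So this term is $o(\omega r)$ by \eqref{stress}.
\end{itemize}
In conclusion
\begin{equation}\label{cons}
|A|\big(E(\vartheta\tau)-E(0)\big)=\omega r\big(O(\vartheta^{1/3})+o(1)\big).
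\end{equation}

Next let
\[
\tilde\phi(x):=\sum_{\text{short},\ x_j\le x<x_k}F_{jk}\frac{\phi_j+\phi_k}2=\phi\Big(\frac{x-\bar x}r\Big)+O(m(x)).
\]
By Lemma \ref{L:geometry}(v) and \eqref{distortion}, $|A|E=\int\tilde\phi\,|A|/|Z_x|\,dx+o(\omega r)$. At time $\vartheta\tau$ we expand the integrand using Lemma \ref{L:geometry}(iv). At time $0$ we use \eqref{bc} and (W3). This gives
\begin{align*}
|A|E(\vartheta\tau)&=\int\tilde\phi\,dx+\omega wr\int\phi'(y)\xi(y,\vartheta)\,dy+o(\omega r),\\
|A|E(0)&=\alpha_0\Big(\int\tilde\phi\,dx+O(\lambda\delta r)\Big)+o(\omega r),
\end{align*}
where $\alpha_0>0$ does not depend on $\phi$. Using \eqref{cons} for one $\phi$ with $\int\phi\ne0$, we get $\alpha_0=1+O(\omega)$. If instead $\int\phi=0$, then $\int\tilde\phi\,dx=o(r)$, and the limit satisfies $\int\phi'\xi(\cdot,\vartheta)\,dy=O(\vartheta^{1/3})$. Letting $\vartheta\to0$ shows that $\xi_{yy}(\cdot,0)=0$.

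\step{4} a Liouville theorem.

From now on $\zeta$ denotes the limit. By \eqref{limit}, the functions $\zeta_\pm:=\sqrt2\,\xi\mp\eta$ solve $\partial_\vartheta\zeta_\pm=\mp\sqrt2\,\mathcal L\zeta_\pm$. For $R\ge1$ set, according to the two forms of $\mathcal L$,
\[
\|v\|_R^2:=\int\frac{|v|^2\,d\mu_\infty}{(R+|y|)^{10}}\qquad\text{or}\qquad\|v\|_R^2:=\sum_j\frac{|v_j|^2}{(R+|j|)^{7/2}} .
\]
Let $v$ be a holomorphic solution of $\partial_\vartheta v=-\sqrt2\,\mathcal Lv$ which grows in $y$ at most as in \eqref{growth}, and let $|\beta|<\frac\pi2$. We claim that, along segments in the interior of $D_\infty$,
\begin{equation}\label{gronwall}
\|v(\vartheta+te^{i\beta})\|_R\le e^{C_\beta t/R}\|v(\vartheta)\|_R\qquad\text{for }t\ge0 .
\end{equation}

In the first case, integration by parts gives
\[
\frac d{dt}\|v\|_R^2\le-c_\beta\int\frac{|v_y|^2\,dy}{(R+|y|)^{10}}+C_\beta\int\frac{|v|^2\,dy}{(R+|y|)^{12}} .
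\]
Partition $\R$ into intervals $I$ of length comparable to $\kappa(R+|y|)$. On each of them
\[
\sup_I|v|^2\le2|I|\int_I|v_y|^2dy+\frac2{\mu_\infty(I)}\int_I|v|^2d\mu_\infty ,
\]
and $\mu_\infty(I)\ge c_\kappa$ by (W2). For small $\kappa$ the gradient term is absorbed, and \eqref{gronwall} follows.

In the second case, $\mathcal L$ is nonnegative on $\ell^2$. Conjugation by the weight $(R+|j|)^{-7/4}$ changes it by an operator of norm at most $C\sum_{l\geq1}l^{-3}\big(l/R+(l/R)^{7/4}\big)\le C/R$. This gives \eqref{gronwall} again.

Suppose that $D_\infty$ is not the quadrant arising from $\bar t=0$. Then it contains an open cone around a direction $-e^{i\beta}$ with $|\beta|<\frac\pi2$. Take $v=\partial_\vartheta^6\zeta_+$ and an interior point $\vartheta$. By \eqref{growth} and Cauchy's estimate, $\|v(\vartheta-Re^{i\beta})\|_R\le CR^{-6}$. Then \eqref{gronwall} gives
\[
\|v(\vartheta)\|_1\le R^5\|v(\vartheta)\|_R\le C/R,
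\]
so $v=0$. Thus $\zeta_+$ is a polynomial in $\vartheta$, and by \eqref{growth} it does not depend on $\vartheta$. Hence $\mathcal L\zeta_+=0$, which forces $\zeta_+$ to be affine in $y$. On the lattice this holds because the symbol of $\mathcal L$ is smooth and positive away from the origin, so that $\zeta_+$ is a polynomial in $j$, of degree at most one by \eqref{growth}.

By symmetry, $\zeta_-$ is affine and independent of $\vartheta$ unless $D_\infty$ is the quadrant arising from $\bar t=T$.

If $\bar t=0$, this conclusion for $\zeta_-$ and Step 3 show that $\zeta_+(\cdot,0)$ is affine. Apply \eqref{gronwall} with $\beta=0$ to $\zeta_+-\zeta_+(\cdot,0)$, starting from a point $\vartheta\downarrow0$. This function vanishes for real $\vartheta>0$, and hence on $D_\infty$. The case $\bar t=T$ is symmetric.

In every case $\zeta$ is affine in $y$ and independent of $\vartheta$. By construction $\zeta(0,0)=0$ and $\zeta(1,0)=\zeta(-1,0)$. Therefore $\zeta=0$. \qed

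\section{Comments and remarks}

\subsection{Other dissipations}
The deduction of Theorem \ref{T:viscous} uses only the stability of classical solutions. The core construction works in $H^k$ for any fixed integer $k\ge4$. The same conclusions therefore hold with any dissipation $\nu(-\Delta)^\sigma$, $\sigma>0$, for solutions which are smooth on time intervals that exhaust $[0,\infty)$ as $\nu\to0$.

\subsection{Integrability of the data}
The $j$-th core has mass $m_js_j$, and the logarithm of its height is $O(m_j^{-2})$. Hence $\int\rho_n\log^{1/2}(2+\rho_n)\,dx\le C$, and $\theta_0\in L\log^{1/2}L(\T^2)$. The approximations are not bounded in any $L^p(\T^2)$ with $p>1$, so the example does not address the range $1<p<\frac43$.

\subsection{What is not proved}
The data in Theorem \ref{T:viscous} depend on $\nu$, as they do in the compactness statements of \cite{DLP,DY}. We do not claim the same behaviour for the single datum $\theta_0$ or for its standard mollifications. Nor do we exclude that a weak solution with datum $\theta_0$ can be built by other means.

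By (a) and the energy balance, $\nu\int_0^T\|\theta^\nu\|_{L^2}^2dt\to0$ for every $T$. The Hamiltonian thus escapes to infinite frequency without being dissipated. So the space-time compactness which rules out anomalous dissipation in \cite[Theorem 3.2]{DLP} is neither automatic nor necessary. Anomalous dissipation of the Hamiltonian, for smooth unforced solutions with strongly convergent data, is not decided here.

\end{document}
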